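\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sz}{\mathsf{z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Instability of ground states in a harmonic potential]{\bf Instability of all ground states and generic growth of the critical norm in the energy super-critical Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Gross--Pitaevskii equation, ground states, nonlinear instability, critical Sobolev norm, resonant system}

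\begin{abstract}
We consider the cubic Gross--Pitaevskii equation with an isotropic harmonic potential in the energy super-critical dimensions $d\geq 5$. We prove that every ground state is nonlinearly unstable, whatever its amplitude and its linearized spectrum: for each $s>1$, an arbitrarily small Schwartz perturbation in the harmonic Sobolev space of order $s$ can make the $H^s$ norm arbitrarily large. The same holds for excited states and for the zero solution. At the scale-invariant regularity $s=(d-2)/2$ we prove that every solution is unstable, and that a generic solution, however small, either blows up in finite time or has unbounded critical norm. The proofs rest on an energy transfer in the planar resonant system, which is embedded in the full equation along a thin filament.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time dynamics of the cubic Gross--Pitaevskii (GP) equation in an isotropic trap,
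\begin{equation}\label{gp}
i\partial_t w=Hw-\sigma|w|^2w,\qquad H:=-\Delta+|x|^2,
\end{equation}
where $w:\R\times\R^d\to\mathbb C$, and $\sigma=1$ (focusing case) or $\sigma=-1$ (defocusing case). The flow conserves the mass $\int|w|^2dx$ and the energy $\int(|\nabla w|^2+|x|^2|w|^2-\frac\sigma2|w|^4)dx$. When the potential is dropped, the dilation $w\mapsto Lw(L^2t,Lx)$ acts on solutions and preserves the norm of $\dot H^{s_c}$, where
\[
s_c:=\frac{d-2}{2}.
\]
We assume that $d\geq5$. Then $s_c>1$, and the conserved quantities do not control this norm. The Cauchy problem is locally well-posed in the spaces
\[
\Sigma^s:=\{f\in H^s(\R^d):\ |x|^sf\in L^2(\R^d)\},\qquad \|f\|_{\Sigma^s}:=\|H^{s/2}f\|_{L^2},
\]
for $s\geq s_c$, a range which excludes the energy space.

Standing waves $w=e^{-i\lambda t}\uu(x)$ are given by the solutions of
\begin{equation}\label{stat}
H\uu-\sigma|\uu|^2\uu=\lambda\uu .
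\end{equation}
Bounded positive solutions in $\Sigma^1$ are called ground states. For $\sigma=1$, Bizo\'n, Ficek, Pelinovsky, and Sobieszek \cite{BFPS} constructed a ground state $\uu_b$ with $\uu_b(0)=b$ for each $b>0$. As $b\to\infty$, these states approach the singular solution of \cite{SKW}. Under non-degeneracy assumptions, it is shown in \cite{BFPS} that $\lambda$ oscillates in this limit for $5\leq d\leq12$ and is monotone for $d\geq13$. That paper left the stability of $\uu_b$ open and suggested that large ground states may be stable for $d\geq13$. The suggestion is supported by \cite{PS} and by \cite{PWW}, where the radial Morse index of the singular solution is shown to be one for $d\geq16$.

A second question is whether the zero solution is stable. The linear flow is periodic, so small waves refocus forever instead of dispersing. For this reason trapped Schr\"odinger equations serve as models \cite{BEF,BMP} of the conjectured turbulent instability of anti-de Sitter space \cite{BR}. That instability was proved for the Einstein--massless Vlasov system, in a scale-invariant norm, by Moschidis \cite{Mos}.

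On the torus $\mathbb T^2$, arbitrarily large growth of Sobolev norms for the cubic equation was obtained near zero in \cite{CKSTT} and near finite-gap tori in \cite{GHHMP}. Unbounded orbits were constructed recently in \cite{Chen}. With a harmonic trap, there are upper bounds for $d=2,3$ \cite{PTV,SZZ}. There are also examples of growth driven by an external time-dependent potential \cite{FR,Cha}, and examples for a coupled lowest Landau level system \cite{ST}. We know of no earlier result on the nonlinear stability or instability, in a well-posedness class, of the zero solution or of the spectrally stable ground states of \eqref{gp} for $d\geq5$.

{\em The aim of this paper} is to settle both questions in the sense of Lyapunov, for perturbations without a symmetry constraint. Both answers are negative. The first theorem treats standing waves.

\begin{theorem}\label{thm-1}
Fix $d\geq5$, $\sigma=\pm1$, and $s>1$. Let $\uu\in\mathcal S(\R^d)$ be any solution of \eqref{stat} with $\lambda\in\R$, for instance a ground state or $\uu=0$. For all $\delta,K>0$ there exist $T>0$ and a solution $w\in C([0,T];\mathcal S)$ of \eqref{gp} such that
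\[
\|w(0)-\uu\|_{\Sigma^s}<\delta,\qquad \|w(T)\|_{\dot H^s}>K,
\]
and
\[
\sup_{0\leq t\leq T}\|w(t)-e^{-i\lambda t}\uu\|_{\Sigma^1\cap L^\infty}<\delta .
\]
\end{theorem}

\begin{rem}
No ground state is therefore orbitally stable in any of the spaces $\Sigma^s$, $s\geq s_c$. This includes the small ground states and those in dimensions $d\geq13$. There is no conflict with spectral stability, because the mechanism is nonlinear. It is also invisible in the energy norm, as the last bound shows.
\end{rem}

\begin{rem}
Below $s_c$, norm inflation in short times follows from scaling \cite{CCT}. For $s\geq s_c$ the growth is a long-time effect. For example, if $\uu=0$ and $\delta$ is small, the local theory forces $T\gtrsim\delta^{-2}$.
\end{rem}

At the critical regularity the instability is present near every solution. Let $T_+\in(0,\infty]$ denote the forward lifespan.

\begin{theorem}\label{thm-2}
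Fix $d\geq5$, $\sigma=\pm1$, and $0<\gamma<\frac{d-4}{6}$.
\begin{itemize}
\item[(i)] For every $\delta>0$ there are arbitrarily large times $T$ with the following property. If $w_0\in\Sigma^{s_c}$ has lifespan $T_+>T$, then there is a solution $w\in C([0,T];\mathcal S)$ of \eqref{gp} such that
\[
\|w(0)-w_0\|_{\Sigma^{s_c}}<\delta,\qquad \|w(T)\|_{\dot H^{s_c}}>(\log\log T)^\gamma .
\]
\item[(ii)] For all initial data in a residual subset of $\Sigma^{s_c}$, either $T_+<\infty$ or
\[
\limsup_{t\to+\infty}\frac{\|w(t)\|_{\dot H^{s_c}}}{(\log\log t)^\gamma}=\infty .
\]
\end{itemize}
\end{theorem}

\begin{rem}
Theorem \ref{thm-2} needs both the trap and super-criticality. Without the potential, small data in $H^{s_c}$ stay small and scatter \cite{CW}. For $d=4$ the critical space is $\Sigma^1$, and small data stay small by conservation of energy.
\end{rem}

\begin{rem}
We do not decide which alternative in (ii) occurs. In particular, we do not prove that small data collapse in finite time. Our perturbations are not radially symmetric.
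\end{rem}

The proofs have three ingredients. First, in the resonant system of the planar trap \cite{FGH,GHT}, a Gaussian slowly pumps kinetic energy into a distant ring of very small mass. Second, a wave in $\R^d$ that is squeezed in two directions interacts with itself only while it focuses on a thin filament. Each cross-section of the filament then obeys the planar resonant system. Third, such a wave can be decoupled from a given solution, either by sending it along an orbit that avoids the center of the trap or by concentrating it further.

Several tools come from earlier work. Lowering the amplitude to justify a resonant approximation is the approach of \cite{CKSTT}. The symmetries of the planar system and its Laguerre representation appear in \cite{FGH,GHT,BBCE}. The passage from long-time instability to generic unboundedness by Baire's theorem follows \cite{Hani,GG}.

\medskip
{\bf Notations.} We write $\|\cdot\|$ for the $L^2$ or $\ell^2$ norm, $D=-i\nabla$, and $G(w)=|w|^2w$. Points of $\R^d$ are split as $x=(y,z)\in\R^2\times\R^{d-2}$, and $H=H_y+H_z$ accordingly.

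\medskip
{\bf Organization of the paper.} Section \ref{sec-prelim} recalls standard facts. Section \ref{sec-planar} establishes the energy transfer in the planar resonant system, and Section \ref{sec-filament} carries it over to \eqref{gp}. Theorems \ref{thm-1} and \ref{thm-2} are proved in Sections \ref{sec-proof-1} and \ref{sec-proof-2}. Section \ref{sec-conclusion} lists the questions that remain.

\section{Preliminary results}\label{sec-prelim}

For $s\geq0$ and $1<p<\infty$, the norm $\|f\|_{\mathcal W^{s,p}}:=\|H^{s/2}f\|_{L^p}$ is equivalent to $\|\langle D\rangle^sf\|_{L^p}+\|\langle x\rangle^sf\|_{L^p}$, see \cite{DG}. The fractional Leibniz rule is thus available, and in particular
\begin{equation}\label{tame}
\|fg\|_{\Sigma^s}\lesssim\|f\|_{\Sigma^s}\|g\|_{L^\infty}+\|f\|_{L^\infty}\|g\|_{\Sigma^s}.
\end{equation}
Hence $\Sigma^k$ is an algebra for $k>d/2$, and a solution in $C([0,T];\Sigma^k)$ with Schwartz data belongs to $C([0,T];\mathcal S)$. Iterating \eqref{tame} in \eqref{stat} shows that ground states are Schwartz functions.

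Put $q=2(d+2)/d$ and $\|w\|_{Z(I)}:=\|w\|_{L^{d+2}(I\times\R^d)}+\|w\|_{L^q(I;\mathcal W^{s_c,q})}$.

\begin{proposition}\label{prop-cauchy}
Each $w_0\in\Sigma^{s_c}$ gives a unique maximal solution of \eqref{gp} in $C([0,T_+);\Sigma^{s_c})$ with finite $Z$ norm on compact intervals. It is a Schwartz function if $w_0$ is. Moreover, let $I=[0,T]$ and let $\tilde w\in C(I;\Sigma^{s_c})$ satisfy $\|\tilde w\|_{Z(I)}\leq K$. If
\[
\varepsilon:=\|w_0-\tilde w(0)\|_{\Sigma^{s_c}}+\|(i\partial_t-H)\tilde w+\sigma G(\tilde w)\|_{L^1(I;\Sigma^{s_c})}\leq\varepsilon_0(K,T),
\]
then $T_+>T$ and $\sup_I\|w-\tilde w\|_{\Sigma^{s_c}}\leq C(K,T)\varepsilon$.
\end{proposition}

\begin{proof}
This is the argument of \cite{CW}. Mehler's formula and \cite{KT} give Strichartz estimates for $e^{-itH}$ on bounded intervals. With Sobolev's inequality they yield
\begin{equation}\label{strichartz}
\|w\|_{Z(I)}+\|w\|_{L^\infty\Sigma^{s_c}}\lesssim_T\|w(0)\|_{\Sigma^{s_c}}+\|(i\partial_t-H)w\|_{L^{q'}\mathcal W^{s_c,q'}+L^1\Sigma^{s_c}} .
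\end{equation}
The Leibniz rule gives $\|w_1\bar w_2w_3\|_{L^{q'}\mathcal W^{s_c,q'}}\lesssim\prod_j\|w_j\|_Z$, and also $\|G(w)\|_{L^{q'}\mathcal W^{k,q'}}\lesssim\|w\|^2_{L^{d+2}}\|w\|_{L^q\mathcal W^{k,q}}$ for all $k\geq0$. All claims follow by contraction on finitely many subintervals where the $Z$ norm is small.
\end{proof}

We need two classical symmetries of the trap. Both are checked by substitution.

\begin{proposition}\label{prop-symm}
{\rm(a)} If $g$ solves \eqref{gp} and $\dot q=2p$, $\dot p=-2q$, then $e^{ip\cdot(x-q/2)}g(t,x-q)$ also solves \eqref{gp}.

{\rm(b)} On $\R^n$, let $S_\ell f:=\ell^{n/2}f(\ell\,\cdot)$. For $\ell\geq1$ put
\[
\omega_\ell(t):=\frac{\ell}{(\cos^22t+\ell^4\sin^22t)^{1/2}},\qquad\theta_\ell(t):=\int_0^t\omega_\ell^2\,dt'.
\]
Then
\begin{equation}\label{lens}
e^{-itH}S_\ell=e^{-i\dot\omega_\ell|x|^2/(4\omega_\ell)}\,S_{\omega_\ell}\,e^{-i\theta_\ell H}.
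\end{equation}
Moreover, $\theta_\ell(t+\frac\pi2)=\theta_\ell(t)+\frac\pi2$, and $\theta_\ell$ maps $(-\frac\pi4,\frac\pi4)$ onto itself with $\tan2\theta_\ell=\ell^2\tan2t$.
\end{proposition}

\section{Energy transfer in the planar resonant system}\label{sec-planar}

In this section all functions are radial functions of $y\in\R^2$, and $H=H_y$. We study the equation
\begin{equation}\label{cr}
i\partial_\tau v=\T(v),\qquad\T(v):=4\int_{-\pi/4}^{\pi/4}e^{i\theta H}G(e^{-i\theta H}v)\,d\theta ,
\end{equation}
which is the continuous resonant equation of \cite{FGH,GHT}. By the lens transform its Hamiltonian is
\[
\mathcal Q(v):=\langle\T(v),v\rangle=4\int_{-\pi/4}^{\pi/4}\|e^{-i\theta H}v\|_{L^4}^4d\theta=4\int_\R\|e^{it\Delta}v\|_{L^4}^4dt .
\]
Strichartz's inequality shows that the trilinear map associated with $\T$ is bounded on $L^2$. Since $\T$ commutes with $e^{i\theta H}$, the operator $H$ obeys a Leibniz rule on this map. By interpolation, $\|\T(v)\|_{\Sigma^k}\leq C_k\|v\|^2\|v\|_{\Sigma^k}$ for even $k$. Schwartz solutions are therefore global, and
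\begin{equation}\label{exp}
\|v(\tau)\|_{\Sigma^k}\leq e^{C_k\|v(0)\|^2|\tau|}\|v(0)\|_{\Sigma^k}.
\end{equation}

The goal of this section is the following result.

\begin{proposition}\label{prop-planar}
Fix $1<\alpha<s$. For every sufficiently large $R$ there is a real $v_0\in\mathcal S(\R^2)$ with $\|v_0\|_{H^k}\leq C_k$ and $\|v_0\|_{\Sigma^k}\leq C_kR^k$ for all $k$, whose solution satisfies
\[
\|v(\tau_*)\|_{\dot H^s}\geq\tfrac12R^{s-\alpha},\qquad\tau_*:=\tfrac18\pi^{3/2}R^3 .
\]
\end{proposition}

\subsection{Laguerre coordinates}
The functions $\varphi_n=\pi^{-1/2}L_n(|y|^2)e^{-|y|^2/2}$ form an orthonormal basis, and $H\varphi_n=(4n+2)\varphi_n$. For $v=\sum v_n\varphi_n$ we have
\[
\T(v)_n=\sum_{j+k=m+n}C_{jkmn}v_jv_k\bar v_m,\qquad C_{jkmn}=2\int_0^\infty e^{-2x}L_jL_kL_mL_n\,dx .
\]
Define
\[
K_0\varphi_n=(n+\tfrac12)\varphi_n,\qquad K_+\varphi_n=(n+1)\varphi_{n+1},\qquad K_-\varphi_n=n\varphi_{n-1}.
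\]
Then $[K_0,K_\pm]=\pm K_\pm$, $[K_-,K_+]=2K_0$, $H=4K_0$, and $-\Delta=2K_0+K_++K_-$. The operators $e^{it\Delta}$ and $e^{i\theta H}$ generate a three-dimensional Lie group $\mathcal G$, whose Lie algebra is spanned by the skew-adjoint combinations of $K_0,K_\pm$. This group acts smoothly on $\mathcal S$. It preserves $\mathcal Q$, by the two formulas for $\mathcal Q$ above, and so it commutes with $\T$. Consequently \eqref{cr} conserves $\|v\|$, $\mathcal Q(v)$, and
\[
\sk(v):=\langle K_0v,v\rangle,\qquad\sz(v):=\langle K_-v,v\rangle=\sum_n(n+1)v_{n+1}\bar v_n .
\]
Note that
\begin{equation}\label{kinetic}
|\sz(v)|\leq\sk(v),\qquad\|\nabla v\|^2=2\sk(v)+2\re\sz(v).
\end{equation}

Let $\mu_n:=4^{-n}\binom{2n}{n}$. We have $\mu_n-\mu_{n+1}=\mu_n/(2n+2)$, and $(n+\frac12)\mu_n^2$ decreases to $1/\pi$.

\begin{lemma}\label{lem-coef}
For all $m,n\geq0$, $C_{m,n,m+n,0}=\mu_m\mu_n$.
\end{lemma}

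\begin{proof}
The generating function of the Laguerre polynomials gives
\[
\sum_{m,n,k}C_{mnk0}\,p^mq^n\zeta^k=\frac{2}{2-p-q-\zeta+pq\zeta}.
\]
Replace $(p,q)$ by $(p/\zeta,q/\zeta)$ with $p,q$ small, and take the constant term in $\zeta$. The result is
\[
\frac1{2\pi i}\oint_{|\zeta|=1/2}\frac{2\,d\zeta}{2\zeta-\zeta^2-p-q+pq}=\frac1{\sqrt{(1-p)(1-q)}}=\sum_{m,n}\mu_m\mu_np^mq^n.\qedhere
\]
\end{proof}

For sequences indexed by $n\geq2$, put $\|e\|_{-\kappa}^2:=\sum n^{-2\kappa}|e_n|^2$ and
\[
\Theta(e,e',e''):=\sum_{m,n\geq2}\mu_m\mu_n|e_m||e_n'|\big(|e''_{m+n-1}|+|e''_{m+n}|+|e''_{m+n+1}|\big).
\]

\begin{lemma}\label{lem-tri}
Let $0\leq\kappa<\frac14$. Then $\Theta(e,e',e'')$ is bounded by a constant times the $\ell^2$ norm of any one of the three sequences times the norms $\|\cdot\|_{-\kappa}$ of the other two.
\end{lemma}

\begin{proof}
By symmetry it suffices to sum over $m\leq n$. Take the terms with $N\leq n<2N$, where $N$ is dyadic. All indices are then below $4N$. We have $\mu_n\lesssim N^{-1/2}$ and $\sum_{m<2N}\mu_m^2\lesssim\log N$. By the Cauchy--Schwarz inequality, these terms contribute at most $CN^{-1/2}(\log N)^{1/2}$ times the product of the three norms in $\ell^2([2,4N])$. Inserting two weights costs a factor $CN^{2\kappa}$, and the sum over $N$ converges.
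\end{proof}

\subsection{Initial data and modulation}
In the rest of the section, $o(1)$ refers to $R\to\infty$ and is uniform in time. Set
\[
\eta:=R^{-\alpha},\quad\mu_*:=\frac{2}{\sqrt\pi R},\quad Y_*:=\mu_*\eta^2,\quad\nu:=\frac{4\mu_*}{R^2}=\frac\pi{\tau_*},\quad X_n:=\frac{4n+2}{R^2}.
\]
Since $\alpha>1$,
\begin{equation}\label{small}
\eta^3=o(Y_*),\qquad Y_*\tau_*=\tfrac\pi4\eta^2R^2=o(1).
\end{equation}
Fix a real nonzero $\psi\in C_c^\infty(-1,1)$. Let $h_R$ be the function $\psi(|y|-R)$, normalized in $L^2(\R^2)$. Then $\|h_R\|_{H^k}\leq C_k$ and $\|(H-R^2)h_R\|\leq CR$. The components of $h_R$ along $\varphi_0$ and $\varphi_1$ are exponentially small. Let $r(0)$ be $\eta h_R$ with these two components removed, and put
\[
v_0:=\varphi_0+r(0).
\]
This function has the bounds stated in Proposition \ref{prop-planar}.

Write $Y(r):=\sum\mu_n|r_n|^2$. The estimate on $(H-R^2)h_R$ gives $\sum(X_n-1)^2|r_n(0)|^2\leq C\eta^2R^{-2}$. So for each fixed $\varepsilon>0$ the modes with $|X_n-1|>\varepsilon$ carry mass $o(Y_*)$. It follows that at $\tau=0$
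\begin{equation}\label{three}
\|r\|^2=(1+o(1))\eta^2,\qquad Y(r)=(1+o(1))Y_*,\qquad\sk(r)=(\tfrac14+o(1))\eta^2R^2 .
\end{equation}
Since $r(0)$ is real and $\|\nabla r(0)\|\leq C\eta$, formula \eqref{kinetic} gives
\begin{equation}\label{z0}
\sz(r(0))=-(\tfrac14+o(1))\eta^2R^2 .
\end{equation}

We decompose the solution as $v=\mathcal Uu$. Here $\mathcal U(\tau)\in\mathcal G$ solves
\[
\dot{\mathcal U}=i\,\mathcal UB,\qquad\mathcal U(0)=I,\qquad B:=\beta K_++\bar\beta K_-,
\]
and $\beta\in\mathbb C$ is determined from $u=\mathcal U^{-1}v$ by
\begin{equation}\label{beta-def}
\beta u_0+2\bar\beta u_2=-\T(u)_1 .
\end{equation}
This is a smooth ordinary differential equation on $\mathcal G$ as long as $|u_0|>2|u_2|$. We have $i\dot u=\T(u)+Bu$, and \eqref{beta-def} says that $\dot u_1=0$. Thus
\[
u=u_0\varphi_0+r,\qquad r=\sum_{n\geq2}r_n\varphi_n .
\]
By Lemma \ref{lem-coef}, with $Y=Y(r)$,
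\begin{align}
i\dot u_0&=(|u_0|^2+2Y)u_0+\T(r)_0,\qquad\T(r)_0=\sum_{m,n}\mu_m\mu_nr_mr_n\bar r_{m+n},\label{eq-u0}\\
i\dot r_n&=2|u_0|^2\mu_nr_n+(Br)_n+E_n,\qquad n\geq2,\label{eq-r}
\end{align}
where
\[
E_n=\bar u_0\sum_{j+k=n}\mu_j\mu_kr_jr_k+2u_0\mu_n\sum_m\mu_mr_{n+m}\bar r_m+\T(r)_n .
\]
Likewise,
\begin{align}
\T(u)_1&=u_0\sum_n\mu_nr_{n+1}\bar r_n+\T(r)_1,\label{T1}\\
\mathcal Q(u)&=|u_0|^4+4|u_0|^2Y+4\re\big(\bar u_0\T(r)_0\big)+\mathcal Q(r).\label{Qu}
\end{align}

\subsection{Almost conserved quantities}

\begin{lemma}\label{lem-cons}
For large $R$ the decomposition exists on $[0,\tau_*]$. On this interval \eqref{three} holds, $\mathcal U=I+o(1)$ in $\mathcal G$, and
\begin{equation}\label{beta}
\beta=-\sum_n\mu_nr_{n+1}\bar r_n+o(Y_*)=O(Y_*).
\end{equation}
\end{lemma}

\begin{proof}
By continuity, it is enough to prove these claims on any interval $[0,\tau_1]\subset[0,\tau_*]$ on which $\|r\|\leq2\eta$ and $Y\leq2Y_*$. Conservation of mass gives $|u_0|^2=1+O(\eta^2)$ there. Since $\|\T(r)\|\leq C\eta^3$, the estimate \eqref{beta} follows from \eqref{beta-def}, \eqref{T1}, and \eqref{small}. Hence $\int|\beta|\,d\tau=o(1)$ and $\mathcal U=I+o(1)$.

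Choose $0<\kappa<\frac14$ with $4\kappa>2-\alpha$, and put $W:=\eta^2R^{-4\kappa}$. Then
\begin{equation}\label{W}
Y_*\leq CW,\qquad W^2\tau_*=o(Y_*).
\end{equation}
H\"older's inequality gives $\|r\|_{-\kappa}^2\leq CY^{4\kappa}\|r\|^{2-8\kappa}\leq CW$. By Lemma \ref{lem-tri} and duality,
\[
\|E\|\leq C(W+\eta^3)\leq CW.
\]

We now remove the exchange of mass between $u_0$ and $r$ by a normal form. For $m,n\geq2$ let
\[
\Omega_{mn}:=1-2\mu_m-2\mu_n+2\mu_{m+n}.
\]
Since $\mu_n-\mu_{n+1}$ decreases, $\Omega_{mn}$ increases in each index. Hence $\Omega_{mn}\geq\Omega_{22}=\frac3{64}$. Put $c_{mn}:=\mu_m\mu_n/\Omega_{mn}$, with $c_{1n}=c_{m1}=0$, and
\[
F:=\bar u_0\sum_{m,n\geq2}c_{mn}r_mr_n\bar r_{m+n}=O(\eta^3).
\]
Differentiate $F$ by means of \eqref{eq-u0} and \eqref{eq-r}. The terms $|u_0|^2u_0$ and $2|u_0|^2\mu_nr_n$ produce $i|u_0|^2\bar u_0\T(r)_0$. The other terms of \eqref{eq-u0} contribute $O(Y_*\eta^3)$. The term $E$ contributes $O(\|E\|\,\|r\|_{-\kappa}^2)=O(W^2)$ by Lemma \ref{lem-tri}. After shifting indices, the term $Br$ contributes $-i\bar u_0$ times
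\begin{multline*}
\beta\sum_{m,n\geq2}\big[(m+1)c_{m+1,n}+(n+1)c_{m,n+1}-(m+n+1)c_{mn}\big]r_mr_n\bar r_{m+n+1}\\
+\bar\beta\sum_{m,n\geq2}\big[m\,c_{m-1,n}+n\,c_{m,n-1}-(m+n)c_{mn}\big]r_mr_n\bar r_{m+n-1}.
\end{multline*}
We have $|c_{m\pm1,n}-c_{mn}|\leq C\mu_m\mu_n/m$, and similarly in $n$. Both brackets are therefore $O(\mu_m\mu_n)$, and this contribution is $O(Y_*\eta^3)$. Altogether,
\[
\dot F=i|u_0|^2\bar u_0\T(r)_0+O(W^2).
\]
By \eqref{eq-u0}, $\frac{d}{d\tau}|u_0|^2=2\im(\bar u_0\T(r)_0)$. Therefore
\[
\frac d{d\tau}\big(|u_0|^4+4\re F\big)=O(W^2).
\]
By \eqref{small} and \eqref{W}, $|u_0|^2$ varies only by $o(Y_*)$. Conservation of mass gives the same bound for $\|r\|^2$. Conservation of $\mathcal Q(u)=\mathcal Q(v)$ and \eqref{Qu} give the same bound for $Y$. This proves the first two relations in \eqref{three}.

Finally, $\sk(u)=\frac12|u_0|^2+\sk(r)$ and $\sz(u)=\sz(r)$. These quantities are changed only by the term $Bu$, and the commutation relations give
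\begin{equation}\label{moments}
\frac d{d\tau}\sk(u)=i\big(\bar\beta\,\sz(r)-\beta\,\overline{\sz(r)}\big),\qquad\frac d{d\tau}\sz(r)=-2i\beta\,\sk(u).
\end{equation}
Thus $|\sk(r(\tau))-\sk(r(0))|\leq o(Y_*)+2\int_0^\tau|\beta|\,\sk(r)\,d\tau'$. Gronwall's inequality yields the last relation in \eqref{three}.
\end{proof}

\subsection{Proof of Proposition \ref{prop-planar}}
We first show that the three relations \eqref{three} confine $r$ to the modes with $X_n\approx1$. The function $\phi(X):=X^{-1/2}+\frac12X-\frac32$ is nonnegative, and $\phi(X)\geq c_\varepsilon(X^{-1/2}+X)$ for $|X-1|\geq\varepsilon$. Since $\mu_*X_n^{-1/2}\leq\mu_n$, Lemma \ref{lem-cons} gives
\[
\sum_n\phi(X_n)|r_n|^2\leq\frac{Y}{\mu_*}+\frac{2\sk(r)}{R^2}-\frac32\|r\|^2=o(\eta^2).
\]
Hence, for each $\varepsilon>0$,
\[
\sum_{|X_n-1|\geq\varepsilon}(X_n^{-1/2}+X_n)|r_n|^2=o(\eta^2).
\]
The quantity $|\mu_n-\nu(n+1)|$ is at most $C\mu_*(X_n^{-1/2}+X_n)$ for all $n\geq2$. It is at most $\mu_*(C\varepsilon+o(1))$ when $|X_n-1|\leq2\varepsilon$. As $\varepsilon$ is arbitrary,
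\[
\sum_n|\mu_n-\nu(n+1)|\,|r_n||r_{n+1}|=o(Y_*).
\]
So \eqref{beta} becomes $\beta=-\nu\,\sz(r)+o(Y_*)$. Since $2\sk(u)=1+o(1)$, the second equation in \eqref{moments} reads
\[
\frac d{d\tau}\sz(r)=i\nu\,\sz(r)+o(Y_*).
\]
Integrate up to $\tau_*=\pi/\nu$. By \eqref{small} and \eqref{z0}, $\sz(r(\tau_*))=(\frac14+o(1))\eta^2R^2$. Then \eqref{kinetic} gives $\|\nabla r(\tau_*)\|=(1+o(1))\eta R$.

Because $\mathcal U=I+o(1)$, the operator $\mathcal U^{-1}\Delta\,\mathcal U-\Delta$ is a combination of $K_0,K_\pm$ with coefficients $o(1)$. Thus $\|\nabla\mathcal Ur\|=(1+o(1))\eta R$ at time $\tau_*$. By interpolation,
\[
\|\mathcal Ur\|_{\dot H^s}\geq\|\nabla\mathcal Ur\|^s\|r\|^{1-s}=(1+o(1))R^{s-\alpha}.
\]
Since $v=u_0\,\mathcal U\varphi_0+\mathcal Ur$ and $\|\mathcal U\varphi_0\|_{\dot H^s}\leq C$, the proposition follows. \hfill$\Box$

\section{Filament solutions of the GP equation}\label{sec-filament}

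We now construct solutions of \eqref{gp} with frequency $\ell M$ in $y$ and frequency $\ell$ in $z$, where $M$ is large. The estimates are uniform in the overall scale $\ell$.

\begin{proposition}\label{prop-filament}
Fix $1<\alpha<s$ and an integer $k\geq s$. There is a constant $\Gamma_k$ with the following property. Let $R$ be large, and let
\[
M\geq\exp\exp(\Gamma_kR^3),\qquad0<a\leq M^{-1},\qquad\ell\geq1 .
\]
Let $T$ be the least element of $\pi\mathbb N$ with $a^2T\geq2\pi\tau_*$. Then \eqref{gp} has a solution $g\in C([0,T];\mathcal S)$, independent of $k$, such that
\begin{equation}\label{g-ends}
\|g(0)\|_{\Sigma^s}\leq C\,aM^s\ell^{s-s_c},\qquad\||D_y|^sg(T)\|\geq c\,R^{s-\alpha}aM^s\ell^{s-s_c},
\end{equation}
where $C,c>0$ do not depend on $R,M,a,\ell$. Moreover, for $t\in[0,T]$, real $0\leq j\leq k$, and multi-indices $|\mathbf j|\leq k$,
\begin{align}
\|g(t)\|_{\Sigma^j}&\leq C_{R,k}\,a\ell^{-s_c}(\ell M)^j,\label{g-sob}\\
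|\partial^{\mathbf j}g(t,x)|&\leq C_{R,k}\,(\ell M)^{|\mathbf j|}\zeta(t)\big(1+\omega_{\ell M}(t)|y|+\omega_\ell(t)|z|\big)^{-k},\label{g-point}
\end{align}
where $\zeta:=a\,\omega_{\ell M}(\omega_\ell/\ell)^{s_c}$ satisfies $\int_0^T\zeta^2dt\leq a^2T\leq CR^3$.
\end{proposition}

\begin{proof}
{\em Step 1: an exact change of variables.} Let $S$ act as $S_{\ell M}$ in $y$ and as $S_\ell$ in $z$. Write
\[
g(t)=a\ell^{-s_c}e^{-itH}Sf .
\]
Apply \eqref{lens} in $y$ and in $z$, and take $\theta:=\theta_{\ell M}(t)$ as the new time. Multiplication by a phase commutes with $G$, so \eqref{gp} becomes
\begin{equation}\label{eq-f}
i\partial_\theta f=-\sigma a^2\rho\,\mathcal N_{\theta,\vartheta}(f),\qquad\mathcal N_{\theta,\vartheta}(f):=e^{i\theta H_y+i\vartheta H_z}G\big(e^{-i\theta H_y-i\vartheta H_z}f\big).
\end{equation}
Here $\vartheta:=\theta_\ell(t)$ and $\rho:=(\omega_\ell(t)/\ell)^{d-2}\in(0,1]$ are regarded as functions of $\theta$. The interval $0\leq t\leq T$ corresponds to $0\leq\theta\leq T$.

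We work in the algebra $\Sigma^n$, $n:=2k+2d$, on which $e^{i\theta H_y+i\vartheta H_z}$ is unitary. The cubic vector field $\rho\,\mathcal N_{\theta,\vartheta}$ is bounded and Lipschitz on bounded sets, uniformly in all parameters. It is $\frac\pi2$-periodic in $\theta$, because $e^{-i\pi H/2}$ is a constant phase times the reflection $x\mapsto-x$.

For $|\theta|<\frac\pi4$ we have
\[
\tan2\vartheta=M^{-2}\tan2\theta,\qquad\rho^{-2/(d-2)}\leq1+\ell^4\tan^22t=1+\tan^22\vartheta .
\]
Outside a set of $\theta$ of measure $O(M^{-1})$, it follows that $|\vartheta|+|1-\rho|\leq CM^{-1}$. Also $\|e^{i\vartheta H_z}h-h\|_{\Sigma^n}\leq|\vartheta|\,\|h\|_{\Sigma^{n+2}}$. Consequently, uniformly in $\ell$,
\begin{equation}\label{mean}
\Big\|\frac2\pi\int_{-\pi/4}^{\pi/4}\rho\,\mathcal N_{\theta,\vartheta}(h)\,d\theta-\frac1{2\pi}\T(h)\Big\|_{\Sigma^n}\leq\frac CM\|h\|^3_{\Sigma^{n+2}},
\end{equation}
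where $\T$ acts in $y$ for each fixed $z$.

{\em Step 2: averaging.} Let $v$ be the solution from Proposition \ref{prop-planar}. Take $\chi\in C_c^\infty(\R^{d-2};[0,1])$ with $\chi=1$ on the unit ball. The function
\[
f_*(\tau,y,z):=\chi(z)\,v(-\sigma\chi(z)^2\tau,y)
\]
solves $i\partial_\tau f_*=-\sigma\T(f_*)$. Since $v_0$ is real, $v(-\tau)=\overline{v(\tau)}$. Hence
\begin{equation}\label{f-ends}
\||D_y|^sf_*(0)\|\leq C,\qquad\|f_*(0)\|_{\Sigma^s}\leq CR^s,\qquad\||D_y|^sf_*(\tau_*)\|\geq cR^{s-\alpha}.
\end{equation}
By \eqref{cr} and \eqref{exp}, on $[0,\tau_*+1]$ we have
\[
\|f_*\|_{\Sigma^{n+2}}+\|\partial_\tau f_*\|_{\Sigma^n}\leq\Lambda:=e^{C_kR^3}.
\]

Let $f$ solve \eqref{eq-f} with $f(0)=f_*(0)$, and put $\tilde f(\theta):=f_*(a^2\theta/2\pi)$. The defect of $\tilde f$ in the integral form of \eqref{eq-f} is, up to a factor of modulus one,
\[
e(\theta)=a^2\int_0^\theta\Big(\rho\,\mathcal N_{\theta',\vartheta}(\tilde f)-\frac1{2\pi}\T(\tilde f)\Big)d\theta' .
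\]
On each period $\tilde f$ varies by at most $Ca^2\Lambda$ in $\Sigma^n$. Freeze $\tilde f$ on each full period and use \eqref{mean}. Estimate the last incomplete period directly. Since $a^2T\leq CR^3$, this gives
\[
\sup_{[0,T]}\|e\|_{\Sigma^n}\leq CR^3\Lambda^3(M^{-1}+a^2).
\]
As long as $\|f-\tilde f\|_{\Sigma^n}\leq1$, Gronwall's inequality yields
\[
\|f-\tilde f\|_{\Sigma^n}\leq CR^3\Lambda^3M^{-1}\exp(C\Lambda^2R^3).
\]
The right side is below $\frac12$ if $\Gamma_k$ is large. Therefore $f$ exists on $[0,T]$, and
\begin{equation}\label{f-bound}
\sup_{[0,T]}\|f\|_{\Sigma^n}\leq\Lambda+1,\qquad\|f(T)-f_*(\tau_*)\|_{\Sigma^n}\leq1 .
\end{equation}

{\em Step 3: the bounds on $g$.} For every $h$,
\[
\|Sh\|_{\Sigma^s}\leq C(\ell M)^s\||D_y|^sh\|+C\ell^s\|h\|_{\Sigma^s},\qquad\||D_y|^sSh\|=(\ell M)^s\||D_y|^sh\| .
\]
Moreover, $e^{-iTH}=\pm1$ and $M\geq R$. So \eqref{g-ends} follows from \eqref{f-ends} and \eqref{f-bound}. Estimate \eqref{g-sob} holds because $e^{-itH}$ is unitary on $\Sigma^j$.

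Conjugation by $e^{-itH}$ rotates the pair $(x,D)$. Hence $\partial^{\mathbf j}g=a\ell^{-s_c}e^{-itH}S(Pf)$, where $P$ is a polynomial of degree at most $|\mathbf j|$ in $(x,D)$ with coefficients $O((\ell M)^{|\mathbf j|})$. By \eqref{lens},
\[
|\partial^{\mathbf j}g(t,x)|=\zeta(t)\,\big|(e^{-i\theta H_y-i\vartheta H_z}Pf)(\omega_{\ell M}y,\omega_\ell z)\big| .
\]
The embedding $\|\langle x\rangle^kh\|_{L^\infty}\lesssim\|h\|_{\Sigma^{k+d}}$ now gives \eqref{g-point}. Finally, $\zeta^2dt=a^2\rho\,d\theta$, which gives the bound on $\int\zeta^2dt$.
\end{proof}

\section{Proof of Theorem \ref{thm-1}}\label{sec-proof-1}

We add to the standing wave a filament solution that keeps away from the center of the trap. The two waves then interact only through negligible terms. These terms act for a long time, however, and we need to control the linearized flow without any assumption on its spectrum.

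\subsection{The linearized flow}
Regard $L^2(\R^d;\mathbb C)$ as a real Hilbert space, and let $J$ be multiplication by $-i$. Put
\[
G'(h)\xi:=2|h|^2\xi+h^2\bar\xi,\qquad\mathcal L:=H-\lambda-\sigma G'(\uu),\qquad\A:=J\mathcal L .
\]
The operator $\mathcal L$ is self-adjoint. The group $e^{t\A}$ acts on every $\Sigma^j$ and preserves $\langle\mathcal L\xi,\xi\rangle$. The next lemma is a form of the exponential trichotomy for linear Hamiltonian systems, compare \cite{LZ}.

\begin{lemma}\label{lem-lin}
There is a decomposition $I=P_++P_-+P_0$ into projections commuting with $\A$, and a number $N_0$, with the following properties.
\begin{itemize}
\item[(a)] Each of $P_\pm$ is a finite sum of operators $\langle\,\cdot\,,\phi\rangle\phi'$ with $\phi,\phi'\in\mathcal S$.
\item[(b)] For $t\geq0$ and every $j$, $\|e^{-t\A}P_+\|_{L^2\to\Sigma^j}+\|e^{t\A}P_-\|_{L^2\to\Sigma^j}\leq C_j(1+t)^{N_0}$.
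\item[(c)] The operators $e^{t\A}P_0$, $t\in\R$, are uniformly bounded on $L^2$ and on $\Sigma^j$ for each odd $j\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the following form of Keldysh's theorem \cite[Chapter V, Theorems 8.1 and 10.1]{GK}. If $A_0$ is self-adjoint, $A_0^{-1}$ belongs to a Schatten class, and $B_0$ is bounded, then $A_0+B_0$ has compact resolvent and its root vectors span a dense subspace. After complexification this applies to $i\A$, with $A_0=iJH$. The root vectors are Schwartz functions by elliptic regularity.

Let $\Pi_n$ be the Riesz projection of $\A$ onto the eigenvalues of modulus at most $n$. It is real and of finite rank. Since $\A^*=-J\A J^{-1}$, we have $\Pi_n^*=J\Pi_nJ^{-1}$. Thus $\Pi_n$ has the form stated in (a), and $\ker\Pi_n=(J\operatorname{ran}\Pi_n)^\perp$. The increasing spaces $J\operatorname{ran}\Pi_n$ have dense union, and $\Sigma^1$ embeds compactly in $L^2$. Hence $\|\xi\|\leq\varepsilon_n\|\xi\|_{\Sigma^1}$ on $\ker\Pi_n$, with $\varepsilon_n\to0$. Fix $n$ so large that
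\[
\langle\mathcal L\xi,\xi\rangle\geq\tfrac12\|\xi\|_{\Sigma^1}^2\qquad\text{for }\xi\in\Sigma^1\cap\ker\Pi_n .
\]
Put $P_0:=I-\Pi_n$. Split $\Pi_n=P_++P_-$, where $P_+$ corresponds to the eigenvalues with positive real part. Claims (a) and (b) are then facts of linear algebra.

Conservation of $\langle\mathcal L\xi,\xi\rangle$ gives (c) on $\Sigma^1$. The equivalence $\|\xi\|_{\Sigma^{j+2}}\approx\|\A\xi\|_{\Sigma^j}+\|\xi\|_{\Sigma^j}$ extends it to all odd $j$. The adjoint of $e^{t\A}P_0$ is $Je^{-t\A}P_0J^{-1}$, so (c) holds on the dual of $\Sigma^1$ as well. Interpolation gives (c) on $L^2$.
\end{proof}

\subsection{A filament that avoids the center}
Fix $\alpha\in(1,s)$. In Proposition \ref{prop-filament} take $\ell=1$ and $a=\delta'M^{-s}$. First choose $\delta'\in(0,1)$ to be a small multiple of $\delta$. Then fix $R$ so large that the constant $c$ in \eqref{g-ends} satisfies
\begin{equation}\label{choice-R}
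c\,\delta'R^{s-\alpha}>K+\|\uu\|_{\dot H^s}+1 .
\end{equation}
From now on $M\to\infty$, and constants may depend on $\delta'$, $R$, and $\uu$. We have
\[
\omega_1\equiv1,\qquad\zeta=a\omega_M\leq M^{1-s},\qquad\int_0^T\zeta^2dt\leq C,\qquad T\leq CM^{2s}.
\]
A quantity is called {\em negligible} if it is $O(M^{-N})$ for every $N$, uniformly in $t\in[0,T]$.

Let $e_y\in\R^2\times\{0\}$ and $e_z\in\{0\}\times\R^{d-2}$ be unit vectors. Define
\[
q(t):=M^{5/6}(e_y\cos2t+e_z\sin2t),\qquad p:=\tfrac12\dot q,
\]
and
\[
h(t,x):=e^{i\lambda t}e^{ip\cdot(x-q/2)}g(t,x-q).
\]
By Proposition \ref{prop-symm}(a), $e^{-i\lambda t}h$ solves \eqref{gp}. Since $|q|=|p|=M^{5/6}$, estimates \eqref{g-sob} and \eqref{g-point} give
\begin{equation}\label{h-bounds}
\|h(t)\|_{\Sigma^j}\leq C_jaM^j,\qquad\|\partial^{\mathbf j}h(t)\|_{L^\infty}\leq C_{\mathbf j}M^{|\mathbf j|}\zeta(t).
\end{equation}
The translation changes the bound on $\|g(0)\|_{\Sigma^s}$ only by a fixed factor and a term $O(aM^{5s/6})=o(1)$. At time $T$ the vector $p$ is parallel to $e_z$. Hence, for large $M$,
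\begin{equation}\label{h-ends}
\|h(0)\|_{\Sigma^s}<\tfrac12\delta,\qquad\||D_y|^sh(T)\|\geq c\,\delta'R^{s-\alpha}.
\end{equation}

\begin{lemma}\label{lem-avoid}
For each $\phi\in\mathcal S$ and each $j$, the norm $\|\phi h\|_{\Sigma^j}$ is negligible.
\end{lemma}

\begin{proof}
On $|x|\geq M^{1/4}$, use the decay of $\phi$ and \eqref{h-bounds}. Let $|x|\leq M^{1/4}$, and let $q_y,q_z$ be the components of $q$. If $|\sin2t|\geq M^{-1/2}$, then $|z-q_z|\geq\frac12M^{1/3}$. Otherwise $\omega_M\geq\frac12M^{-1/2}$ and $|y-q_y|\geq\frac12M^{5/6}$, so that $\omega_M|y-q_y|\geq\frac14M^{1/3}$. In both cases \eqref{g-point}, with $k$ arbitrarily large, shows that $h$ and its derivatives are negligible.
\end{proof}

\subsection{Construction of the solution}
We look for $w=e^{-i\lambda t}(\uu+h+\xi)$. The correction $\xi$ has to solve
\begin{equation}\label{eq-xi}
\partial_t\xi=\A\xi+\mathcal F(\xi),\qquad\mathcal F(\xi):=i\sigma\big(G'(h)\xi+\mathcal R(\xi)\big),
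\end{equation}
where
\[
\mathcal R(\xi):=G(\uu+h+\xi)-G(\uu)-G(h)-G'(\uu)\xi-G'(h)\xi .
\]
Fix an odd integer $j>\max(s,d/2)$ and use the norm
\[
\|\xi\|_\X:=\|\xi\|+M^{-j}\|\xi\|_{\Sigma^j}.
\]
By Lemma \ref{lem-lin}(c), $e^{t\A}P_0$ is bounded on $\X$ uniformly in $t$ and $M$. By \eqref{h-bounds}, the Leibniz rule, and interpolation,
\begin{equation}\label{lin-h}
\|G'(h)\xi\|_\X\leq C\zeta(t)^2\|\xi\|_\X .
\end{equation}
By Lemmas \ref{lem-lin}(a) and \ref{lem-avoid}, the operators $P_\pm G'(h)$ have negligible norm on $\X$.

Up to conjugation, each monomial in $\mathcal R$ contains either the product $\uu h$ or two factors $\xi$. So $\|\mathcal R(0)\|_\X$ is negligible. On the ball $\|\xi\|_\X\leq\varepsilon\leq1$, the algebra property of $\Sigma^j$ shows that $\mathcal R$ is Lipschitz, with constant at most $CM^{3j}\varepsilon$ plus a negligible term.

We solve \eqref{eq-xi} by integrating the unstable modes backward from time $T$:
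\begin{equation}\label{fixed}
\xi(t)=\int_0^te^{(t-t')\A}(P_0+P_-)\mathcal F(\xi)\,dt'-\int_t^Te^{(t-t')\A}P_+\mathcal F(\xi)\,dt' .
\end{equation}
Equip $C([0,T];\Sigma^j)$ with the norm
\[
\|\xi\|_*:=\sup_{0\leq t\leq T}\exp\Big(-A\int_0^t\zeta^2dt'\Big)\|\xi(t)\|_\X .
\]
By \eqref{lin-h}, the part of \eqref{fixed} containing $P_0G'(h)\xi$ has operator norm at most $C/A$. Fix $A$ so that this is at most $\frac12$. Since $\int_0^T\zeta^2dt\leq C$, the norm $\|\cdot\|_*$ is equivalent to the supremum norm, uniformly in $M$.

Fix $N>3j+2s(N_0+1)$. On the ball $\|\xi\|_*\leq M^{-N}$, all remaining parts of \eqref{fixed} have Lipschitz constant $O(T^{N_0+1}M^{3j-N})=o(1)$. Their value at $\xi=0$ is negligible. For large $M$ the contraction principle therefore gives a solution with
\[
\sup_{0\leq t\leq T}\|\xi(t)\|_{\Sigma^j}\leq CM^{j-N}=o(1).
\]
The initial value $\xi(0)$ lies in the range of $P_+$. Hence $w(0)\in\mathcal S$ and $w\in C([0,T];\mathcal S)$. The first two bounds of Theorem \ref{thm-1} follow from \eqref{choice-R} and \eqref{h-ends}. The third follows from \eqref{h-bounds}, which gives $\|h\|_{\Sigma^1\cap L^\infty}\leq CM^{1-s}=o(1)$. \hfill$\Box$

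\section{Proof of Theorem \ref{thm-2}}\label{sec-proof-2}

For $s=s_c$, neither the bounds \eqref{g-ends} nor the time $T$ depend on $\ell$. We can thus decouple the filament from any given solution by letting $\ell\to\infty$.

\subsection{Instability of every solution}
Since $\gamma<\frac{d-4}6=\frac{s_c-1}3$, we can choose $\alpha\in(1,s_c)$ with $s_c-\alpha>3\gamma$. Apply Proposition \ref{prop-filament} with
\[
s=s_c,\qquad k=d,\qquad M=\exp\exp(\Gamma_dR^3),\qquad a=\delta'M^{-s_c}.
\]
Here $\delta'\in(0,1)$ is chosen so small that $\|g(0)\|_{\Sigma^{s_c}}<\delta/2$. As $R\to\infty$ we have $T\to\infty$ and $\log\log T\leq CR^3$. For all large $R$ and all $\ell\geq1$, it follows from \eqref{g-ends} that
\begin{equation}\label{g-large}
\|g(T)\|_{\dot H^{s_c}}\geq c\,\delta'R^{s_c-\alpha}>(\log\log T)^\gamma+1 .
\end{equation}
Fix such an $R$. This fixes $M$, $a$, and $T$, independently of $w_0$.

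Suppose that $w_0$ has lifespan greater than $T$. By Proposition \ref{prop-cauchy} and the density of $\mathcal S$, there is a solution $U\in C([0,T];\mathcal S)$ with $\|U(0)-w_0\|_{\Sigma^{s_c}}<\delta/2$. Below, constants may depend on everything except $\ell$.

By \eqref{g-sob} and \eqref{g-point}, $\|g(t)\|_{\Sigma^{s_c}}\leq C$ and $\|g(t)\|_{L^\infty}\leq C\zeta(t)$. Then \eqref{tame} bounds $G(g)$ in $L^1([0,T];\Sigma^{s_c})$. By \eqref{strichartz},
\[
\|U+g\|_{Z([0,T])}\leq C .
\]

The function $U+g$ solves \eqref{gp} up to the error $G(U+g)-G(U)-G(g)$. Up to conjugation, this error is a sum of terms $Ug^2$ and $U^2g$. From the formula for $\omega_\ell$ and the inequality $\omega_{\ell M}\leq M\omega_\ell$,
\[
\zeta(t)\leq C\ell\,(1+\ell^2|\sin2t|)^{-d/2}.
\]
Multiplication by $U$ is bounded on $\Sigma^{s_c}$. Hence \eqref{tame} gives
\[
\|Ug^2\|_{\Sigma^{s_c}}\leq C\zeta(t),\qquad\|U^2g\|_{\Sigma^{s_c}}\leq C .
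\]
The decay of $U$ and \eqref{g-point} also give $\|U^2g\|_{\Sigma^j}\leq C\ell^j\zeta(t)$ for integers $j\leq d$. By interpolation,
\[
\|U^2g\|_{\Sigma^{s_c}}\leq C\min\{1,\ell^{s_c}\zeta(t)\}\leq C\min\{1,(\ell|\sin2t|)^{-d/2}\}.
\]
After integration in time, the error is $O(\ell^{-1})$ in $L^1([0,T];\Sigma^{s_c})$.

Let $w$ be the solution with $w(0)=U(0)+g(0)\in\mathcal S$, so that $\|w(0)-w_0\|_{\Sigma^{s_c}}<\delta$. By Proposition \ref{prop-cauchy}, for large $\ell$ it exists on $[0,T]$ and
\[
\|w(T)-U(T)-g(T)\|_{\Sigma^{s_c}}\leq C\ell^{-1}.
\]
Since $\|g(T)\|\leq C\ell^{-s_c}$ and $U(T)\in\mathcal S$, the inner product of $U(T)$ and $g(T)$ in $\dot H^{s_c}$ tends to zero. Thus $\|w(T)\|_{\dot H^{s_c}}\geq\|g(T)\|_{\dot H^{s_c}}-o(1)$ as $\ell\to\infty$. With \eqref{g-large}, this proves part (i).

\subsection{Generic growth}
For an integer $K\geq3$, let $\mathcal B_K$ be the set of data in $\Sigma^{s_c}$ for which $T_+=\infty$ and
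\[
\|w(t)\|_{\dot H^{s_c}}\leq K(\log\log t)^\gamma\qquad\text{for all }t\geq K .
\]
Every datum for which (ii) fails lies in some $\mathcal B_K$. It suffices to show that each $\mathcal B_K$ is nowhere dense.

Let $\mathcal O$ be an open set containing some $w_0\in\mathcal B_K$. Apply part (i) with an exponent $\gamma'\in(\gamma,\frac{d-4}6)$, with $\delta$ small, and with $T\geq K$ so large that $(\log\log T)^{\gamma'-\gamma}>K$. We obtain a solution with $w(0)\in\mathcal O$ and
\[
\|w(T)\|_{\dot H^{s_c}}>K(\log\log T)^\gamma .
\]
By Proposition \ref{prop-cauchy}, all data near $w(0)$ have solutions on $[0,T]$ that satisfy the same strict inequality. So $\mathcal O$ contains a ball disjoint from $\mathcal B_K$. This proves part (ii). \hfill$\Box$

\section{Conclusion}\label{sec-conclusion}

For $d\geq5$, no standing wave of the cubic GP equation in an isotropic trap is Lyapunov stable in any of the well-posedness spaces $\Sigma^s$, $s\geq s_c$. The change in the solution curve at $d=13$ found in \cite{BFPS} therefore does not restore nonlinear stability. In the critical space, the data with global bounded solutions form a meagre set, and arbitrarily small data can have solutions that do not remain global and bounded.

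Three questions are left open. The first is whether arbitrarily small data can collapse in finite time. The growth constructed here occurs in waves whose self-interaction over one period stays weak, so an additional focusing mechanism would be needed. The second is whether the instability survives in radial symmetry, which excludes our filaments. The third is whether Theorem \ref{thm-2}(ii) holds in $\Sigma^s$ for $s>s_c$, and what the true rate of growth is. The iterated logarithm comes from two uses of Gronwall's inequality and is unlikely to be sharp.

\end{document}
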